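\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{A fast dynamo solving the unforced Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

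\begin{document}
\maketitle

\begin{abstract}
We prove that a viscous fluid subject to no body force can be a fast dynamo. At every viscosity, we find smooth steady solutions of the unforced Navier--Stokes equations in a periodic channel whose magnetic growth rate stays bounded below as the resistivity vanishes. They are driven only by tangential motion of the walls and are arbitrarily close to plane Couette flow. One adds to the velocity of one wall a small pattern, repeated with a long period $L$; any pattern satisfying a symmetry and one generic condition will do. For all small resistivities the growth rate is $(\log L+O(1))/L$, with either perfectly conducting or pseudo-vacuum walls. The proof combines a resistivity-uniform estimate in $H^{-1/2}$, valid for Lipschitz flows, with a trace computation that detects an unstable mode from the wall data.
\end{abstract}

\section{Introduction}

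Let $\T=\R/2\pi\Z$, and consider the periodic channel and the plane Couette flow
\[
\Omega_L:=\T\times(0,\pi)\times(\R/L\Z),\qquad \bar u(x,y,z):=(y,0,1).
\]
Fix a tangential vector field $a=(a_1,0,a_3)\in C_c^\infty(\T\times\R)$. Set $\alpha_j(x):=\int_\R a_j(x,z)\,dz$ and assume that
\begin{equation}\label{eq:pattern}
a(x+\pi,z)=-a(x,z),\qquad \int_\T\alpha_1'(x)\alpha_3'(x)\,dx\neq0.
\end{equation}
Fix also $\eta\in C_c^\infty(\R)$ with $\int\eta=1$. An example of \eqref{eq:pattern} is $a=\eta(z)\cos x\,(1,0,1)$. For $f$ decaying in $z$, write $f^{[L]}:=\sum_{j\in\Z}f(\cdot,z+jL)$. The velocity field is to solve the steady Navier--Stokes equations
\begin{equation}\label{eq:NS}
\begin{cases}
u\cdot\nabla u+\nabla P=\nu\Delta u,\qquad \div u=0&\text{in }\Omega_L,\\
u=\bar u&\text{on }y=\pi,\\
u=\bar u+(\eps a+\eps'\eta\,\mathrm e_z)^{[L]}&\text{on }y=0,
\end{cases}
\end{equation}
with $P$ periodic in $x$ and $z$. The constant $\eps'$ is a second-order correction chosen to keep the pressure periodic, so that not even a mean pressure gradient drives the fluid.

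For a resistivity $\kappa>0$, the magnetic field solves
\begin{equation}\label{eq:induction}
\partial_tB=\curl(u\times B)+\kappa\Delta B,\qquad \div B=0,
\end{equation}
with one of the two standard conditions on the walls:
\begin{equation}\label{eq:BC}
\begin{aligned}
(+)\quad&B_2=\partial_yB_1=\partial_yB_3=0&&\text{(perfect conductor)},\\
(-)\quad&B_1=B_3=\partial_yB_2=0&&\text{(pseudo-vacuum)}.
\end{aligned}
\end{equation}
Let $\gamma(u,\kappa)$ be the supremum of $\liminf_{t\to\infty}\frac1t\log\|B_t\|_{L^2}$ over all nonzero finite-energy solutions.

\begin{theorem}\label{thm:main}
Let $\nu>0$ and let $a$ satisfy \eqref{eq:pattern}. For every sufficiently small $\eps>0$ there are $C,L_0>0$ such that the following holds for all $L\geq L_0$. There exist $\eps'=O(\eps^2)$, a smooth solution $u$ of \eqref{eq:NS} with $\|u-\bar u\|_{C^1}=O(\eps)$, and $\kappa_0>0$ such that, for either condition in \eqref{eq:BC} and all $\kappa\in(0,\kappa_0]$,
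\[
0<\frac{\log L-C}{L}\leq\gamma(u,\kappa)\leq\frac{\log L+C}{L}.
\]
The lower bound is realized by an eigenmode. The constants in $O(\cdot)$ depend only on $\nu$, $a$ and $\eta$.
\end{theorem}

\begin{remark}
If $\nu>1/2$, the fluid finds this flow by itself. Let $U$ be the difference between $u$ and any Leray--Hopf solution with the same wall velocity. The energy inequality and the Poincar\'e inequality on $(0,\pi)$ give $\frac12\frac{d}{dt}\|U\|_{L^2}^2\leq(\frac12+O(\eps)-\nu)\|U\|_{L^2}^2$. Thus for small $\eps$ every motion of the fluid converges exponentially to a fast dynamo.
\end{remark}

\subsection{Dynamos}

A flow is a \emph{fast dynamo} if $\gamma(u,\kappa)$ stays bounded below by a positive constant as $\kappa\to0$. Whether such flows exist is a question of Zeldovich and Sakharov, recorded in \cite[Problem 1994-28]{Arnold}; see \cite{CG} for its history. It has now been answered on $\T^3$. Lipschitz examples were given in \cite{CZSV1,Niebel}, and Rowan \cite{Rowan} found a smooth random one. Coti Zelati, Sorella and Villringer \cite{CZSV2} then constructed an open set of smooth autonomous fast dynamos. On curved manifolds, Benaroya, Enciso and Peralta-Salas \cite{BEP} showed that generic volume-preserving Anosov flows are fast dynamos.

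As both \cite{Rowan} and \cite{CZSV2} point out, the constructions in flat space start from a velocity field designed to satisfy exact identities. A viscous fluid on $\T^3$ can sustain such a field only if a body force is applied. The physical question is whether a fluid that obeys its own equations of motion can be a fast dynamo. Helical flows, including Taylor--Couette flows, are known to be slow dynamos \cite{NFV1,NFV2}, and there is numerical evidence that an unsteady boundary-driven flow is a fast one \cite{OConnor}. To our knowledge, Theorem~\ref{thm:main} is the first proof that a solution of the unforced Navier--Stokes equations is a fast dynamo. It also shows that such dynamos accumulate at plane Couette flow, which is planar and hence not a dynamo at all \cite{Zeldovich}.

The result has limits. The growth rate is small, $\kappa_0$ is not quantified, and the lower wall moves like a stretching belt rather than a rigid plate. We do not address the nonlinear saturation of the field, nor the general theory for random flows that is asked for in \cite{Rowan}.

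\subsection{Discussion of the proof}

The mechanism is a form of Parker's $\alpha\omega$ dynamo \cite{Parker}. Fluid is carried along the channel in the $z$ direction. Near each copy of the pattern, particles are displaced slightly in $y$ and are slightly advanced or delayed. For a field oscillating in time, the delay is a phase, and the two effects together convert a little streamwise flux into wall-normal flux. Between copies, the Couette shear turns wall-normal field back into streamwise field, with a gain of order $L$.

At $\kappa=0$, an eigenmode is a fixed point of a return operator on a cross-section. After division by $L$, this operator converges in norm to a compact one, of the stretch--fold--shear type introduced by Bayly and Childress \cite{BC}. Here we use three ideas from \cite{CZSV2}: the return time serves as the phase, the shear is sent to infinity, and the two Hodge components of the field are measured in different fractional Sobolev norms. In \cite{CZSV2} the limit has rank one and the phase is chosen to give it a nonzero eigenvalue. We can choose neither the map nor the phase, since both are dictated by \eqref{eq:NS}. Instead we compute the trace of the square of the limit, and \eqref{eq:pattern} shows that it is nonzero (Lemma~\ref{lem:trace}).

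To restore the resistivity we remove the walls by reflection. This leaves a velocity field that is only Lipschitz, so the perturbation theorem of \cite{CZSV2} is not available. We replace it with a direct three-dimensional estimate, Proposition~\ref{prop:apriori}. Up to lower-order terms, a mode $B\in H^{-1/2}$ is determined by two passive scalars: the electric potential, in $H^{1/2}$, and the component of $B$ along $u$, in $H^{-1/2}$. In these spaces scalars grow at no more than half the stretching rate. Hence ideal eigenvalues above half the stretching rate persist for small $\kappa$, and ours lies at almost the full rate.

\section{Proof of the main result}

We begin with the fluid. Let $\Sigma:=\T\times(0,\pi)\times\R$, let $H^m_c$ be the space of $V$ with $e^{c\langle z\rangle}V\in H^m(\Sigma)$, and let
\[
\mathcal NV:=-\nu\Delta V+\bar u\cdot\nabla V+V_2\mathrm e_x
\]
be the linearization at $\bar u$. We use Romanov's theorem \cite{Romanov} on the stability of Couette flow. It states that for $r,R>0$ and $\Im s\geq0$, the Orr--Sommerfeld problem
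\[
(\partial_y^2-r^2)^2\phi=irR\,(y-s)(\partial_y^2-r^2)\phi,\qquad \phi=\phi'=0\text{ at }y=0,\pi,
\]
has only the solution $\phi=0$.

\begin{lemma}\label{lem:linear}
There is $c>0$ such that for every $f\in H^1_c$ and every tangential $b\in C_c^\infty(\T\times\R)$, the problem
\[
\mathcal NV+\nabla P=f,\qquad\div V=0,\qquad V|_{y=0}=b,\qquad V|_{y=\pi}=0
\]
has a unique solution $V\in H^3_c$, and $\|V\|_{H^3_c}+\|\nabla P\|_{H^1_c}\leq C\|f\|_{H^1_c}+C(b)$.
\end{lemma}

\begin{proof}
Subtracting $\curl\big(y\chi(y)(-b_3,0,b_1)\big)$, with $\chi$ a cutoff near $y=0$, we may assume $b=0$. Let $\mathcal V$ consist of the fields in $H^1_0(\Sigma)$ with zero flux through each section $z=\mathrm{const}$. Let $\mathcal Q$ consist of the functions in $L^2(\Sigma)$ with zero mean on each section. Solving the divergence equation in each cell $j<z<j+1$ \cite[Chapter III]{Galdi} shows that $\div:\mathcal V\to\mathcal Q$ is onto. Its kernel $\mathcal V_0$ contains all divergence-free fields in $H^1_0$. Therefore
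\begin{equation}\label{eq:saddle}
(V,P)\mapsto(\mathcal NV+\nabla P,\div V),\qquad \mathcal V\times\mathcal Q\to\mathcal V^*\times\mathcal Q,
\end{equation}
is an isomorphism provided $\mathcal N:\mathcal V_0\to\mathcal V_0^*$ is one.

To check this, take the Fourier transform in $(x,z)$, with frequency $(k,\ell)\in\Z\times\R$. The transport term is skew, so the real part of the quadratic form is $\nu\|\nabla V\|^2+\Re\int V_2\overline{V_1}$. If $\nu(k^2+\ell^2)\geq1$, this is uniformly coercive. If $k=0$, the system is triangular, with uniformly coercive blocks for $(V_2,V_3)$ and for $V_1$. The remaining frequencies form a compact set on which $k\neq0$. There the system for $(V,P)$ is a compact perturbation of the Stokes system on $H^1_0(0,\pi)^3\times L^2(0,\pi)$ and depends continuously on $\ell$, so it suffices to prove injectivity. For an element of the kernel, eliminating the pressure gives, with $r^2=k^2+\ell^2$,
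\[
\nu(\partial_y^2-r^2)^2V_2=i(ky+\ell)(\partial_y^2-r^2)V_2,\qquad V_2=V_2'=0\text{ at }y=0,\pi.
\]
Romanov's theorem, applied after conjugation if $k<0$, gives $V_2=0$. The energy identity then gives $V=0$, and $ikP=0$.

Conjugation by $e^{c\langle z\rangle}$ respects the constraints defining $\mathcal V$ and $\mathcal Q$, and changes \eqref{eq:saddle} by $O(c)$ in norm. For small $c$ we thus obtain a unique weak solution in $H^1_c$. The local estimates for the Stokes system \cite[Chapter IV]{Galdi}, summed over cells, give the stated bound.
\end{proof}

Since $\nabla P\in H^1_c$, the pressure converges exponentially to constants $P_\pm$ as $z\to\pm\infty$. The jump $J(f,b):=P_+-P_-$ is linear, and bounded in $f$. Let $V^1$ be the solution with data $(0,a)$. By uniqueness, $V^1$ and its pressure gradient change sign under $x\mapsto x+\pi$, so $J(0,a)=0$.

On the other hand, $J(0,\eta\,\mathrm e_z)\neq0$. Indeed, for these data the solution does not depend on $x$, and $W(y):=\int V_3\,dz$ satisfies $\nu W''=J$, $W(0)=1$ and $W(\pi)=0$. The flux vanishes, so $\int_0^\pi W=0$, which is impossible if $W$ is linear.

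\begin{proposition}\label{prop:flow}
For small $\eps$ and $L\in[1,\infty]$ there are $V_L\in H^3_c$ and $\eps'$ such that
\[
\|V_L-\eps V^1\|_{H^3_c}+|\eps'|\leq C\eps^2,\qquad \lim_{L\to\infty}\|V_L-V_\infty\|_{H^3_c}=0,
\]
and, for finite $L$, the field $u:=\bar u+V_L^{[L]}$ is a smooth solution of \eqref{eq:NS}. Moreover, with $C$ independent of $L$,
\begin{equation}\label{eq:decay}
|u-\bar u|+|\nabla(u-\bar u)|\leq C\eps\, e^{-c\dist(z,L\Z)}.
\end{equation}
\end{proposition}

\begin{proof}
Set $W^{[\infty]}:=W$. Let $\mathcal B_L(W,V)$ be the solution in Lemma~\ref{lem:linear} with $f=-W^{[L]}\cdot\nabla V$ and $b=\eps'\eta\,\mathrm e_z$, where $\eps'$ is chosen so that $J(f,b)=0$. Since $H^3\subset C^1$, the bilinear maps $\mathcal B_L$ are bounded on $H^3_c$ uniformly in $L$. The contraction principle solves $V_L=\eps V^1+\mathcal B_L(V_L,V_L)$ with the stated bounds. Dominated convergence gives $\mathcal B_L(V_\infty,V_\infty)\to\mathcal B_\infty(V_\infty,V_\infty)$, and hence $V_L\to V_\infty$.

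Because $J=0$, we may normalize the pressure to decay at both ends. Summing the equation for $V_L$ over its translates then gives \eqref{eq:NS}, with a periodic pressure. Smoothness follows from elliptic regularity, and \eqref{eq:decay} from Sobolev embedding.
\end{proof}

From now on $\eps$ is so small that $\frac12\leq u_3\leq2$. Let $\mathsf R$ be the reflection $y\mapsto-y$, and extend $u$ to the torus $\T_L:=\T^2\times(\R/L\Z)$ by $u\circ\mathsf R=\mathsf Ru$. As $u_2$ vanishes on the walls, the extension is Lipschitz and divergence-free. It satisfies \eqref{eq:decay}, where now $\bar u=(U(y),0,1)$ with $U(y):=|y|$ on $[-\pi,\pi]$. The induction equation on $\T_L$ preserves each of the classes $B\circ\mathsf R=\pm\mathsf RB$, and on that class it is equivalent to \eqref{eq:induction} with the condition $(\pm)$ of \eqref{eq:BC}. We fix a sign and work on $\T_L$ in the corresponding class.

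Write $\|\cdot\|_s$ for the $H^s$ norm on a torus. We use three facts, each obtained by interpolation between integer exponents and duality.
\begin{enumerate}
\item[(i)] Multiplication by a Lipschitz function is bounded on $H^s$ for $|s|\leq1$.
\item[(ii)] If $f$ is a bi-Lipschitz map with Jacobian in $[\frac14,4]$, then composition with $f$ has norm at most $C(\Lip f)^{1/2}$ on $H^{1/2}$. Its adjoint, the push-forward of densities, has the same bound on $H^{-1/2}$.
\item[(iii)] The bracket $\{p,m\}:=\partial_x(p\,\partial_ym)-\partial_y(p\,\partial_xm)=\partial_xp\,\partial_ym-\partial_yp\,\partial_xm$ satisfies $\|\{p,m\}\|_{-1/2}\leq C(\Lip m)\|p\|_{1/2}$.
\end{enumerate}

Let $X_t$ be the volume-preserving stochastic flow $dX=u(X)\,dt+\sqrt{2\kappa}\,dW$, where $W$ is a Brownian motion. We have the representation formulas (see \cite{Eyink})
\begin{equation}\label{eq:FK}
e^{t(\kappa\Delta-u\cdot\nabla)}\phi=\E\,[\phi\circ X_t^{-1}],\qquad B_t=\E\,[(DX_t\,B_0)\circ X_t^{-1}].
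\end{equation}

\begin{lemma}\label{lem:stretch}
There is $C$ such that, for large $L$ and with $\Lambda:=(\log L+C)/L$, we have for all $t\geq0$
\[
\limsup_{\kappa\to0}\E\,\Lip(X_t^{\pm1})\leq(CL)^3e^{\Lambda t}.
\]
\end{lemma}

\begin{proof}
Every path obeys $\Lip(X_t^{\pm1})\leq e^{Ct}$. It therefore suffices to prove the bound pathwise when $\sup_{s\leq t}|\sqrt{2\kappa}W_s|\leq1$. Mollifying $u$ preserves \eqref{eq:decay} and $|U'|\leq1$, so we may assume that $u$ is smooth.

Along a trajectory $(x_s,y_s,z_s)$, the variable $\tilde z_s:=z_s-\sqrt{2\kappa}W^3_s$ increases with speed $u_3\geq\frac12$. By \eqref{eq:decay} it crosses each cell $|\tilde z-jL|\leq L/2$ in time $L+O(1)$. Let $s_j$ be the time at which $\tilde z$ is closest to $jL$. Within that cell the linearized equation reads
\[
\dot\delta=U'(y_s)\delta_2\,\mathrm e_x+O(e^{-c|s-s_j|/2})\,\delta .
\]
Substituting $\delta=\tilde\delta+\big(\int_{s_j}^sU'(y_{s'})\,ds'\big)\tilde\delta_2\,\mathrm e_x$ gives an equation for $\tilde\delta$ whose coefficients are $O((1+|s-s_j|)^2e^{-c|s-s_j|/2})$, hence integrable. So the propagator across a cell is a bounded matrix with bounded inverse, placed between two shears $I+O(L)\,\mathrm e_x\otimes\mathrm e_y$. The shears of adjacent cells combine into a single one of the same form. At most $t/(L-C)+2$ cells are visited, so $DX_t$ and its inverse are bounded by $(CL)^{t/(L-C)+3}$.
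\end{proof}

The next estimate uses only Lemma~\ref{lem:stretch} and the fact that $u$ is Lipschitz and divergence-free, with $u_3$ bounded below. Set
\[
\mathcal D_\kappa B:=\curl(u\times B)+\kappa\Delta B,\qquad n:=1/u_3 .
\]
For any $B$, with $E:=u\times B$, we have the algebraic identity
\begin{equation}\label{eq:split}
B=\psi u+n\,(E_2,-E_1,0),\qquad \psi:=nB_3 .
\end{equation}

\begin{proposition}\label{prop:apriori}
Let $\Gamma$ be a compact subset of $\{\Re\lambda>\Lambda/2\}$. There is $C=C(u,\Gamma)$ such that, for all small $\kappa$, all $\lambda\in\Gamma$, and all divergence-free mean-zero $B\in H^1$,
\[
\|B\|_{-1/2}\leq C\big(\|(\lambda-\mathcal D_\kappa)B\|_{-1/2}+\|B\|_{-1}\big).
\]
\end{proposition}

\begin{proof}
\emph{Scalar estimates.} Let $\mathcal R:=(\lambda+u\cdot\nabla-\kappa\Delta)^{-1}$. By \eqref{eq:FK}, (ii) and Lemma~\ref{lem:stretch}, we can fix $t$ so large that, for all small $\kappa$, the scalar semigroup at time $t$ has norm at most $\frac12e^{t\min_\Gamma\Re\lambda}$ on both $H^{1/2}$ and $H^{-1/2}$. Summing its Laplace transform over intervals of length $t$ gives
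\begin{equation}\label{eq:R1}
\|\mathcal Rf\|_{\pm1/2}\leq C\|f\|_{\pm1/2}.
\end{equation}
The energy inequality $\Re\lambda\|\mathcal Rf\|_0^2+\kappa\|\nabla\mathcal Rf\|_0^2\leq|\langle f,\mathcal Rf\rangle|$ and interpolation give
\begin{equation}\label{eq:R2}
\|\mathcal Rf\|_{s}\leq C\kappa^{-s/2}\|f\|_0,\qquad \|\mathcal Rf\|_{s}\leq C\kappa^{-(1+s)/2}\|f\|_{-1},\qquad s\in\{0,\tfrac12\}.
\end{equation}

Let $F:=(\lambda-\mathcal D_\kappa)B$, which we may assume lies in $H^{-1/2}$. Put
\[
Z:=\|B\|_{-1/2}+\|F\|_{-1/2},\qquad M:=\|B\|_{-1}+\|F\|_{-1/2}+\kappa^{1/4}Z .
\]
It suffices to show that $\|B\|_{-1/2}\leq CM$. The energy inequality for $B$ and interpolation give
\[
\kappa\|B\|_1^2\leq C\|B\|_0^2+C\|F\|_{-1/2}\|B\|_{1/2}\leq CZ^{4/3}\|B\|_1^{2/3},
\]
and hence
\begin{equation}\label{eq:energy}
\|B\|_1\leq C\kappa^{-3/4}Z,\qquad \|B\|_0\leq C\kappa^{-1/4}Z .
\end{equation}

\emph{The electric potential.} Write $B=\curl A$ and $F=\curl G$, with $A$ and $G$ divergence-free. Give $G$ mean zero and $A$ the mean $\lambda^{-1}\fint E$. Then $\|A\|_0\leq C\|B\|_{-1}$, and the equation for $B$ becomes
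\[
E=\nabla p+E',\qquad E':=\lambda A-\kappa\Delta A-G,
\]
for a mean-zero $p\in H^1$. By \eqref{eq:energy}, $\|E'\|_0\leq CM$.

Write $((\nabla u)A)_i:=\partial_iu_k\,A_k$. We have
\[
E=\nabla(u\cdot A)-u\cdot\nabla A-(\nabla u)A,\qquad \div(u\cdot\nabla A)=\div(A\cdot\nabla u).
\]
Thus $q:=p-u\cdot A$ solves $\Delta q=-\div(A\cdot\nabla u+(\nabla u)A)$, so $\|q\|_1\leq C\|A\|_0$. The identity $u\cdot E=0$ says that $u\cdot\nabla p=-\lambda\,u\cdot A+\kappa\,u\cdot\Delta A+u\cdot G$. Therefore
\[
(\lambda+u\cdot\nabla-\kappa\Delta)p=\lambda q+u\cdot G-\kappa\div\big((\nabla u)A+\nabla q\big)-\kappa\,\partial_iu_k\,\partial_iA_k .
\]
Apply \eqref{eq:R1} to the first two terms and \eqref{eq:R2} to the last two. With \eqref{eq:energy}, this yields
\[
\|p\|_{1/2}\leq C\big(\|A\|_0+\|G\|_{1/2}+\kappa^{3/4}\|B\|_0\big)\leq CM .
\]
In particular $\|E\|_{-1/2}\leq CM$.

\emph{The component along $u$.} The third component of the equation is $(\lambda+u\cdot\nabla-\kappa\Delta)B_3=B\cdot\nabla u_3+F_3$. Multiplying by $n$ and using \eqref{eq:split}, we get
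\[
(\lambda+u\cdot\nabla-\kappa\Delta)\psi=\{p,n\}+E_1'\partial_yn-E_2'\partial_xn+nF_3-\kappa\div(B_3\nabla n)-\kappa\nabla n\cdot\nabla B_3 .
\]
By (i), (iii) and \eqref{eq:R1}--\eqref{eq:energy},
\[
\|\psi\|_{-1/2}\leq C\big(\|p\|_{1/2}+\|E'\|_0+\|F\|_{-1/2}+\kappa^{1/2}\|B\|_0+\kappa\|B\|_1\big)\leq CM .
\]
Now \eqref{eq:split} gives $\|B\|_{-1/2}\leq CM$.
\end{proof}

We turn to $\kappa=0$. Call $\lambda\neq0$ an \emph{ideal eigenvalue} if $\lambda B=\curl(u\times B)$ for some nonzero $B\in H^{-1/2}(\T_L)$ in our symmetry class. We describe these through the electric field on a cross-section. Let
\[
\X:=\{w=w_1\,dx+w_2\,dy:\ w\in H^{-1/2}(\T^2),\ \curl w\in H^{-1/2}(\T^2)\}.
\]
Each $w\in\X$ is uniquely $dp+\sigma$ with $p$ mean-zero and $\sigma$ divergence-free, and $\|w\|_\X\simeq\|p\|_{1/2}+\|\sigma\|_{1/2}$. By (i) and (iii), Lipschitz functions are bounded multipliers on $\X$. By (ii), an orientation-preserving map $f$ as in (ii) acts boundedly on $\X$ by
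\[
f_*w=d(p\circ f^{-1})+f_*\sigma ,
\]
since $f_*\sigma\in L^2$ and its curl is the push-forward of the density $\curl\sigma$. Let $\X_\pm$ be the subspace on which $\mathsf R^*w=\mp w$. It corresponds to our class of magnetic fields, and it is preserved by all the operators below.

Use $z$ as time along the streamlines, with horizontal velocity $v:=n\,(u_1,u_2)$. Let $\Phi_z$ be the flow of $v$ started at $z=-L/2$, and let $\tau_z:=\int_{-L/2}^zn(\Phi_{z'},z')\,dz'$ be the travel time. The maps $\Phi_z$ carry the measure $u_3\,dx\,dy$ of one section to that of another, so their Jacobians lie in $[\frac14,4]$. With $S_t(x,y):=(x+tU(y),y)$, remove the Couette shear by setting
\[
h_L:=S_{-L/2}\circ\Phi_{L/2}\circ S_{-L/2},\qquad g_L:=\tau_{L/2}\circ S_{-L/2}-L,\qquad \mathcal T_\lambda w:=(S_L)_*(h_L)_*(e^{-\lambda g_L}w).
\]

\begin{lemma}\label{lem:section}
A number $\lambda\neq0$ is an ideal eigenvalue if and only if $1-e^{-\lambda L}\mathcal T_\lambda$ has a nonzero kernel in $\X_\pm$.
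\end{lemma}

\begin{proof}
Let $B$ be an ideal eigenfunction. Then $E=\lambda A+\nabla p$ with $A,p\in H^{1/2}(\T_L)$, so $w:=E_1\,dx+E_2\,dy$ belongs to $L^2_z\X_\pm$. We have $E_3=-v\cdot w$, and the third component of $\lambda B=\curl E$ is $\lambda B_3=\curl w$. By \eqref{eq:split}, the other two components are
\begin{equation}\label{eq:Cartan}
\partial_zw+d(v\cdot w)+(\curl w)(v_1\,dy-v_2\,dx)+\lambda nw=0 .
\end{equation}
Conversely, a periodic solution $w\in L^2_z\X_\pm$ of \eqref{eq:Cartan} defines an eigenfunction through $\lambda B_3=\curl w$ and \eqref{eq:split}. These two constructions are inverse to each other.

We claim that the solutions of \eqref{eq:Cartan} that are locally $L^2_z\X$ are exactly
\begin{equation}\label{eq:char}
w(z)=(\Phi_z)_*(e^{-\lambda\tau_z}w_0),\qquad w_0\in\X .
\end{equation}
That \eqref{eq:char} is a solution follows from the chain rule for smooth $w_0$, and by density in general. For the converse, write $w=dp+\sigma$ on each section and set $r:=\partial_zp+v\cdot\nabla p+\lambda np$, all gradients now being horizontal. Then \eqref{eq:Cartan} reads
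\[
\partial_z\sigma+v\cdot\nabla\sigma+(\nabla v)\sigma=\lambda p\,dn-\lambda n\sigma-dr .
\]
Take the divergence and use $\div(v\cdot\nabla\sigma)=\div(\sigma\cdot\nabla v-\sigma\div v)$. This gives $\nabla r\in L^2$. The horizontal mean of $r$ is also in $L^2_z$, so $r\in L^2_zH^1$. Thus $p$ and $\sigma$ are $L^2$ solutions of transport equations with Lipschitz velocity, bounded coefficients and $L^2$ sources. Such solutions are given by characteristics \cite{DL}:
\[
\partial_z(p\circ\Phi_z)=(r-\lambda np)\circ\Phi_z,\qquad \partial_z\Phi_z^*\sigma=\Phi_z^*(\lambda p\,dn-\lambda n\sigma-dr).
\]
Adding the differential of the first identity to the second gives $\partial_z\Phi_z^*w=-\lambda(n\circ\Phi_z)\Phi_z^*w$ in $L^2_zH^{-1}$. Hence $e^{\lambda\tau_z}\Phi_z^*w$ is constant, which proves the claim.

Finally, \eqref{eq:char} is periodic if and only if $w(L/2)=w_0$. In terms of $\tilde w:=(S_{L/2})_*w_0$, this says $\tilde w=e^{-\lambda L}\mathcal T_\lambda\tilde w$.
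\end{proof}

On the half $0\leq y\leq\pi$, the map $h_L$ is the flow from $z=-L/2$ to $z=L/2$ of
\begin{equation}\label{eq:interaction}
\frac{d\tilde x}{dz}=v_1-y-zv_2,\qquad\frac{dy}{dz}=v_2,
\end{equation}
and $g_L=\int(n-1)\,dz$ along the same trajectory. Here $v$ and $n$ are evaluated at $(\tilde x+zy,y,z)$. By \eqref{eq:decay}, the right-hand sides and $n-1$ are $O(\eps(1+|z|)^2e^{-c|z|})$ in $C^1$. Proposition~\ref{prop:flow} and dominated convergence therefore give
\[
h_L\to h,\qquad g_L\to g\qquad\text{in $C^1$ on each closed half of $\T^2$},
\]
where $h$ and $g$ are obtained by integrating over all $z\in\R$ with $u=\bar u+V_\infty$. Define
\[
\mathcal Pw:=-U'(y)\Big(\fint w_1\,dx\Big)dy,\qquad \mathcal Lw:=\mathcal P\,h_*(e^{-ig}w).
\]
The operator $\mathcal P$ annihilates exact forms and maps $\X$ boundedly into closed $L^2$ forms. So $\mathcal P$ and $\mathcal L$ are compact on $\X$.

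\begin{lemma}\label{lem:limit}
As $L\to\infty$ and $\lambda\to i$, we have $L^{-1}\mathcal T_\lambda\to\mathcal L$ in the operator norm of $\X$.
\end{lemma}

\begin{proof}
We first show that $L^{-1}(S_L)_*\to\mathcal P$ in norm. Let $w=dp+\sigma$ have norm at most one. By (ii), both $\|(S_L)_*dp\|_\X$ and $\|\curl(S_L)_*\sigma\|_{-1/2}$ are $O(L^{1/2})$. Moreover,
\[
L^{-1}(S_L)_*\sigma=-U'(y)\,(\sigma_1\circ S_{-L})\,dy+O(L^{-1})\quad\text{in }L^2 .
\]
Composition with $S_{-L}$ multiplies the $k$th Fourier mode in $x$ by $e^{-ikL|y|}$. By the Riemann--Lebesgue lemma, for fixed $\sigma\in L^2$ the right-hand side converges to $\mathcal P\sigma$ weakly in $L^2$, hence strongly in $H^{-1/2}$. The convergence is uniform on the unit ball of $H^{1/2}$, because that ball is compact in $L^2$.

Next, with $m_L:=e^{-\lambda g_L}$, the operators $w\mapsto(h_L)_*(m_Lw)$ are uniformly bounded on $\X$. If $w_L=dp_L+\sigma_L$ converges weakly in $\X$ to $w$, then $p_L$ and $\sigma_L$ converge strongly in $L^2$. Hence
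\[
(h_L)_*(m_Lw_L)=d\big((m_Lp_L)\circ h_L^{-1}\big)+(h_L)_*(m_L\sigma_L-p_L\,dm_L)\rightharpoonup h_*(e^{-ig}w).
\]
Since $\mathcal P$ is compact, it follows that $\mathcal P(h_L)_*m_L\to\mathcal L$ in norm. Together the two limits prove the lemma.
\end{proof}

The nondegeneracy condition in \eqref{eq:pattern} enters only in the next step.

\begin{lemma}\label{lem:trace}
For all sufficiently small $\eps>0$, the operator $\mathcal L$ has a nonzero eigenvalue on $\X_\pm$.
\end{lemma}

\begin{proof}
Let $\beta\in L^2(0,\pi)$. Extend it evenly for the sign $+$ and oddly for the sign $-$, so that $\beta\,dy\in\X_\pm$. Then $\mathcal L(\beta\,dy)=(K\beta)\,dy$ is a form of the same type. Let $Y$ be the second component of $h$, and let $\chi\in C_c^\infty(0,\pi)$. Taking the wedge product of $h_*(e^{-ig}\beta\,dy)$ with $\chi\,dy$ and changing variables, we find
\[
\int_0^\pi\chi\,K\beta\,dy=\int_0^\pi\beta(y)\fint\chi(Y)\,\partial_xY\,e^{-ig}\,dx\,dy .
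\]
Since $\chi(Y)\partial_xY=\partial_x\int_0^\pi\chi(y')\mathbf 1_{\{Y>y'\}}\,dy'$, an integration by parts shows that $K$ has the bounded kernel
\[
K(y',y)=i\fint\mathbf 1_{\{Y(x,y)>y'\}}\,\partial_xg\;e^{-ig}\,dx .
\]
Thus $K$ is Hilbert--Schmidt on $L^2(0,\pi)$. By Lidskii's theorem \cite[Chapter 3]{Simon}, the sum of the squares of its eigenvalues is
\[
\operatorname{tr}K^2=\iint K(y',y)K(y,y')\,dy'\,dy .
\]
It suffices to show that this is nonzero.

By \eqref{eq:interaction} and Proposition~\ref{prop:flow}, as $\eps\to0$ we have, uniformly,
\[
Y=y+\eps\xi+o(\eps),\qquad g=O(\eps),\qquad \partial_xg=\eps\,\partial_x\theta+o(\eps),
\]
where
\[
\xi(x,y):=\int_\R V^1_2(x+zy,y,z)\,dz,\qquad\theta(x,y):=-\int_\R V^1_3(x+zy,y,z)\,dz .
\]
The function $\partial_xg\,e^{-ig}$ has zero mean in $x$, so $K(y',y)$ vanishes when $|y'-y|>C\eps$. Also $|K|\leq C\eps$. Define
\[
Q(y,s):=\fint\mathbf 1_{\{\xi(x,y)>s\}}\,\partial_x\theta(x,y)\,dx .
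\]
For each $y$, the level set $\{\xi(\cdot,y)=s\}$ is null for all but countably many $s$. Hence, for almost every $(y,s)$,
\[
\frac{K(y+\eps s,y)}{i\eps}\to Q(y,s),\qquad\frac{K(y,y+\eps s)}{i\eps}\to Q(y,-s).
\]
Both $\xi$ and $\partial_x\theta$ change sign under $x\mapsto x+\pi$, and $\partial_x\theta$ has mean zero. Therefore $Q(y,-s)=Q(y,s)$ almost everywhere. Dominated convergence gives
\[
\lim_{\eps\to0}\eps^{-3}\operatorname{tr}K^2=-\iint Q(y,s)^2\,ds\,dy .
\]

It remains to see that $Q$ is not zero. On the wall $y=0$ we have $V^1=a$ and, by incompressibility, $\partial_yV^1_2=-\partial_xa_1-\partial_za_3$. Hence $\xi(x,0)=0$, $\partial_y\xi(x,0)=-\alpha_1'(x)$ and $\theta(x,0)=-\alpha_3(x)$. Consequently, as $y\to0$,
\[
\int_\R Q(y,s)\,ds=\fint\xi\,\partial_x\theta\,dx=y\fint\alpha_1'\alpha_3'\,dx+o(y).
\]
By \eqref{eq:pattern}, this is nonzero for small $y>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
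Fix $\eps$ small enough for the preceding results, and let $u$ be given by Proposition~\ref{prop:flow}. By \eqref{eq:FK}, $\|B_t\|_{L^2}\leq(\E\Lip X_t)\|B_0\|_{L^2}$. Apply Lemma~\ref{lem:stretch} at one large time $t$ and iterate. This gives $\gamma(u,\kappa)\leq\Lambda+1/L$ for small $\kappa$, which is the upper bound.

\emph{An ideal eigenvalue.} Let $e^{\zeta_0}$ be the eigenvalue of $\mathcal L$ from Lemma~\ref{lem:trace}. Since $\mathcal L$ is compact, there is a closed disc $D$ centered at $\zeta_0$ such that $1-e^{-\zeta}\mathcal L$ is invertible on $\X_\pm$ for $\zeta\in\partial D$. Choose $\omega_L\in\frac{2\pi}L\Z$ with $\omega_L\to1$, and set
\[
\lambda(\zeta):=i\omega_L+\frac{\log L+\zeta}{L},\qquad \mathcal M_L(\zeta):=e^{-\lambda(\zeta)L}\,\mathcal T_{\lambda(\zeta)}=e^{-\zeta}L^{-1}\mathcal T_{\lambda(\zeta)} .
\]
The family $\mathcal M_L$ is holomorphic, and by Lemma~\ref{lem:limit} it converges to $e^{-\zeta}\mathcal L$ uniformly on $D$. For large $L$, the operator $1-\mathcal M_L(\zeta)$ is therefore Fredholm of index zero on $D$, and has a uniformly bounded inverse on $\partial D$.

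Suppose it were injective throughout $D$ for a sequence $L\to\infty$. The maximum principle would bound $(1-\mathcal M_L(\zeta_0))^{-1}$ uniformly. Then $1-e^{-\zeta_0}\mathcal L$ would be invertible, which is false. So by Lemma~\ref{lem:section}, for all large $L$ the circle $\Gamma:=\lambda(\partial D)$ contains no ideal eigenvalue and encloses one, say $\lambda_0$, with eigenfunction $B^0$. Throughout $\lambda(D)$ we have
\[
\Re\lambda\geq\frac{\log L-C}{L}>\frac\Lambda2,\qquad \Im\lambda\neq0 .
\]

\emph{Persistence.} Fix such an $L$, and consider divergence-free mean-zero fields in our symmetry class. We claim that for small $\kappa$,
\begin{equation}\label{eq:resolvent}
\|B\|_{-1/2}\leq C\|(\lambda-\mathcal D_\kappa)B\|_{-1/2},\qquad\lambda\in\Gamma,\quad B\in H^1 .
\end{equation}
Otherwise there are $\kappa_j\to0$, $\lambda_j\to\lambda\in\Gamma$ and $B^j$ with $\|B^j\|_{-1/2}=1$ and $\|(\lambda_j-\mathcal D_{\kappa_j})B^j\|_{-1/2}\to0$. By Proposition~\ref{prop:apriori}, $\|B^j\|_{-1}$ stays bounded away from zero. A subsequence converges weakly in $H^{-1/2}$ and strongly in $H^{-1}$. Its limit is a nonzero ideal eigenfunction with eigenvalue on $\Gamma$, a contradiction.

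The operator $\lambda-\mathcal D_\kappa:H^1\to H^{-1}$ is Fredholm of index zero. By \eqref{eq:resolvent} it is invertible for $\lambda\in\Gamma$, and the fields $(\lambda-\mathcal D_\kappa)^{-1}B^0$ are bounded in $H^{-1/2}$. Any weak limit $B$ of these fields as $\kappa\to0$ solves $\lambda B-\curl(u\times B)=B^0$. Since $\lambda$ is not an ideal eigenvalue, $B=B^0/(\lambda-\lambda_0)$. By dominated convergence,
\[
\frac1{2\pi i}\oint_\Gamma(\lambda-\mathcal D_\kappa)^{-1}B^0\,d\lambda\rightharpoonup B^0\neq0\qquad\text{as }\kappa\to0 .
\]
So for every small $\kappa$ the resolvent fails to be holomorphic inside $\Gamma$, and $\mathcal D_\kappa$ has an eigenvalue $\lambda_\kappa$ there.

Its eigenfunction $B^\kappa$ lies in $H^2(\T_L)$, so the restriction of $B^\kappa$ to the channel satisfies \eqref{eq:BC}. As $\lambda_\kappa$ is not real, $\Re B^\kappa$ and $\Im B^\kappa$ are linearly independent. The real solution $\Re(e^{\lambda_\kappa t}B^\kappa)$ of \eqref{eq:induction} therefore has norm comparable to $e^{t\Re\lambda_\kappa}$ for all $t\geq0$. Since $\Re\lambda_\kappa\geq(\log L-C)/L$, this proves the lower bound.
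\end{proof}

\end{document}
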